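\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Optimal form of two criteria]{Optimal form of two criteria for linear and algebraic independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The criteria of Nesterenko and of Philippon deduce linear resp. algebraic independence from integer forms resp. polynomials that are small, but not too small, at a given point. We determine the best possible conclusion of both criteria when the upper and lower estimates involve two different exponents. The answer is given by the same formula in both cases. If the ratio of the exponents is fixed, the classical bounds remain bounded, whereas the true one tends to infinity with the exponents. We also obtain measures of independence, and show that they are sharp whenever our bound is an integer. The lower bounds rest on one descent lemma that applies to rational subspaces as well as to algebraic varieties. The extremal points are given by explicit recursions.
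\end{abstract}

\maketitle

{\footnotesize Math Subject Classification 2020: 11J72, 11J85, 11J82, 11J13}

\section{Introduction}

\subsection{Two hypotheses on small values}

Let $\theta=(\theta_1,\ldots,\theta_m)$. Write $\rk\theta$ for the dimension of the $\Q$-vector space spanned by the $\theta_i$, and $\trdeg\theta$ for the transcendence degree of $\Q(\theta_1,\ldots,\theta_m)$. Let $\|\cdot\|$ be the Euclidean norm. The height $H(\cL)$ of a rational subspace $\cL\subseteq\R^m$ is the covolume of $\cL\cap\Z^m$ in $\cL$, with $H(\{0\})=1$. The size $t(P)$ of a non-zero integer polynomial is its total degree plus the logarithm of the largest modulus of its coefficients.

Throughout, $\tau_1>\tau_2>0$ are real numbers. For $\theta\in\R^m$ we consider the following hypothesis.
\begin{itemize}
\item[(N)] For every large real $Q$ there is $x\in\Z^m$ with
\[
\|x\|\le Q^{1+o(1)},\qquad Q^{-\tau_1+o(1)}\le |x\cdot\theta|\le Q^{-\tau_2+o(1)}.
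\]
\end{itemize}
For $\theta\in\C^m$ its non-linear counterpart reads as follows.
\begin{itemize}
\item[(P)] For every large real $N$ there is a finite set of non-zero $P\in\Z[X_1,\ldots,X_m]$, not all vanishing at $\theta$, that satisfy
\[
t(P)\le N^{1+o(1)},\qquad |P(\theta)|\le \exp\left(-N^{1+\tau_2+o(1)}\right),
\]
and have only finitely many common zeros $z\in\C^m$ with
\begin{equation}\label{eq:ball}
\|z-\theta\|<\exp\left(-N^{1+\tau_1+o(1)}\right).
\end{equation}
\end{itemize}
We write (P$_0$) if there is no common zero at all in \eqref{eq:ball}. By the mean value theorem this is the case if one of the polynomials satisfies $|P(\theta)|\ge\exp(-N^{1+\tau_1+o(1)})$.

\subsection{The criteria of Nesterenko and Philippon}\label{known}

Put
\[
G=\frac{\tau_1}{\tau_2}>1,\qquad \Lambda=1+\tau_1-\tau_2>1.
\]
Nesterenko \cite{nest} proved in 1985 that (N) implies
\begin{equation}\label{eq:N1}\tag{N1}
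\rk\theta\ge\frac{1+\tau_1}{\Lambda}.
\end{equation}
More precisely, for rational subspaces $\cL$ of dimension $d<(1+\tau_1)/\Lambda$ and $\varepsilon>0$ he obtained
\begin{equation}\label{eq:N2}\tag{N2}
\dist(\theta,\cL)\gg H(\cL)^{-\frac{1+\tau_1}{1+\tau_1-d\Lambda}-\varepsilon}.
\end{equation}
Philippon's criterion \cite{phil} of 1986, which is formulated for more general growth functions, shows that (P) implies
\begin{equation}\label{eq:P1}\tag{P1}
1+\trdeg\theta\ge\frac{1+\tau_2}{\Lambda}.
\end{equation}
See Jabbouri \cite{jab} for a quantitative version. The first criterion is the tool behind the theorem of Ball and Rivoal \cite{br} on odd zeta values. The second underlies the results of Diaz \cite{diaz} on the exponential function, and it serves to prove Nesterenko's theorem on modular functions, see \cite[Chapter~3]{lnm}.

In the limiting case $\tau_1=\tau_2$ the bound \eqref{eq:N1} is known to be optimal. We refer to Fischler and Rivoal \cite{fr} and to Fischler, Hussain, Kristensen and Levesley \cite{fhkl} for converse statements. Other proofs of Nesterenko's criterion, and a refinement under divisibility assumptions, can be found in \cite{colmez}, \cite{fz}, \cite{gm}. For $\tau_1>\tau_2$, the question of how much independence actually follows from (N) or (P) has to our knowledge remained open. We answer it for all pairs of exponents.

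\section{Main results: The sharp bounds}

Define
\begin{equation}\label{eq:R}
R=1+\frac{\log(1+\tau_1-\tau_2)}{\log(\tau_1/\tau_2)},\qquad\qquad E_d=\frac{G^{R}-1}{G^{R-d}-1}\quad (1\le d<R).
\end{equation}
Thus $G^{R-1}=\Lambda$. Since $\Lambda-1=\tau_2(G-1)$, for integers $n\ge0$ we have
\begin{equation}\label{eq:equiv}
n+1\ge R\quad\Longleftrightarrow\quad \tau_2\le 1+G+\cdots+G^{n-1}.
\end{equation}

\begin{theorem}\label{t1}
Let $r$ be an integer. There exist $m$ and $\theta\in\R^m$ satisfying {\rm(N)} and $\rk\theta=r$ if and only if
\[
r\ge R.
\]
Moreover, let $\theta$ satisfy {\rm(N)} and let $\varepsilon>0$. Then all rational subspaces $\cL$ of dimension $d$ with $1\le d<R$ satisfy
\begin{equation}\label{eq:m1}
\dist(\theta,\cL)\gg H(\cL)^{-E_d-\varepsilon}.
\end{equation}
If $R$ is an integer, there is $\theta\in\R^R$ satisfying {\rm(N)} for which none of $E_1,\ldots,E_{R-1}$ can be replaced by a smaller number.
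\end{theorem}

From $\log\Lambda>1-1/\Lambda$ and $\log G<G-1$ we get $R>(1+\tau_1)/\Lambda$ for all parameters. To compare the measures, write
\[
E_d=\frac{1+\tau_1}{1+\tau_1-(1+G^{-1}+\cdots+G^{1-d})\Lambda}.
\]
So \eqref{eq:m1} coincides with \eqref{eq:N2} for $d=1$ and is stronger for every $d\ge2$.

The same numbers govern algebraic independence.

\begin{theorem}\label{t2}
Let $k$ be an integer. There exist $m$ and $\theta\in\C^m$ satisfying {\rm(P)} and $\trdeg\theta=k$ if and only if
\[
1+k\ge R,
\]
and the same is true for {\rm(P$_0$)}. Moreover, let $\theta\in\C^m$ satisfy {\rm(P$_0$)}, where $m<R$, and let $\varepsilon>0$. Then all non-constant $P\in\Z[X_1,\ldots,X_m]$ satisfy
\begin{equation}\label{eq:m2}
-\log|P(\theta)|\le C\, t(P)^{E_m+\varepsilon}
\end{equation}
with $C$ independent of $P$. If $R=m+1$, there is $\theta\in\R^m$ satisfying {\rm(P$_0$)} for which $E_m$ cannot be replaced by a smaller number.
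\end{theorem}

For fixed $G$, the right hand sides of \eqref{eq:N1}, \eqref{eq:P1} stay bounded as $\tau_2\to\infty$, while $R$ tends to infinity. Here are two numerical examples.
\[
\begin{array}{c|cc|cc}
 & \multicolumn{2}{c|}{\text{lower bound for }\rk\theta} & \multicolumn{2}{c}{\text{lower bound for }\trdeg\theta}\\
(\tau_1,\tau_2) & \text{\eqref{eq:N1}} & \text{optimal} & \text{\eqref{eq:P1}} & \text{optimal}\\ \hline
(200,100) & 2 & 8 & 0 & 7\\
(1100,1000) & 11 & 50 & 9 & 49
\end{array}
\]
Our examples settle the optimality of the measures only for integral $R$, and we treat only the growth functions in (N) and (P). This leaves two questions.

\begin{problem}
Are the exponents $E_d$ optimal also when $R$ is not an integer?
\end{problem}

\begin{problem}
Find the analogue of Theorem~\ref{t2} when the degrees and the logarithmic heights in (P) are bounded by different powers of $N$.
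\end{problem}

Section~\ref{common} contains the part of the argument that is common to both theorems. We prove Theorem~\ref{t1} in Section~\ref{lin} and Theorem~\ref{t2} in Section~\ref{alg}. In Section~\ref{final} we discuss sparse sequences of forms and the connection with the inequality of Marnat and Moshchevitin \cite{mamo}.

\section{Regular sequences and a descent lemma}\label{common}

\subsection{The extremal pattern}\label{pattern}

Let $n=\lceil R\rceil-1\ge1$. For $i\ge0$ put
\[
p_i=G^i,\qquad b_i=p_{i+1}+\cdots+p_{i+n},\qquad q_i=p_i+b_i.
\]
Up to normalization these are the data of the regular graph of Schmidt and Summerer \cite{ss}. By \eqref{eq:equiv} we have $\tau_2p_i\le b_{i-1}$, and clearly $b_i=Gb_{i-1}$. Given a large real $\sigma$, choose $i$ with $b_{i-1}\le\tau_2\sigma<b_i$. Then
\begin{equation}\label{eq:cover}
p_i\le\sigma,\qquad \tau_2\sigma\le b_i\le\tau_1\sigma,\qquad i=O(\log\sigma).
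\end{equation}

\subsection{The descent lemma}

As in \cite{nest}, \cite{phil}, we will cut a subspace or variety close to $\theta$ with the given forms or polynomials until nothing is left. The classical bounds result from charging the largest possible loss to every step. However, a step with a large loss also moves the variety away from $\theta$, so the later steps take place at a smaller scale and cost less. The lemma makes this precise. In the applications $s(Z)$ measures how close $Z$ is to $\theta$, and $w(Z)$ measures this relative to the size of $Z$.

\begin{lemma}\label{descent}
Let $c\ge0$ and let $\sigma_1\ge1$ be an integer. For every integer $\sigma\ge\sigma_1$ let a real number $u(\sigma)$ be given with
\[
(1+\tau_2)\sigma\le u(\sigma)\le(1+\tau_1)\sigma.
\]
Let $\cZ_1,\cZ_2,\ldots$ be disjoint sets, and let $s\ge0$ and $w$ be real functions on their union with the following properties.
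\begin{enumerate}
\item[(i)] We have $w(Z)\le s(Z)+c$ for all $Z$.
\item[(ii)] If $Z\in\cZ_j$ and $s(Z)>u(\sigma)+c$, then there is $y\in[u(\sigma),s(Z)]$ such that either
\begin{equation}\label{eq:stop}
w(Z)\le\sigma+s(Z)-y+c,
\end{equation}
or $j\ge2$ and some $Z'\in\cZ_{j-1}$ satisfies
\begin{equation}\label{eq:step}
s(Z')\le\min\{s(Z),y+c\},\qquad w(Z)\le w(Z')+\sigma+s(Z)-y+c.
\end{equation}
\end{enumerate}
Then for $1\le j<R$ and $Z\in\cZ_j$ we have
\[
w(Z)\le\left(1-\frac1{E_j}\right)s(Z)+O(1),
\]
where the implied constant depends only on $c,\sigma_1,\tau_1,\tau_2$.
\end{lemma}

\begin{proof}
Put $v(\sigma)=u(\sigma)-\sigma$. We only use the levels at which $v$ sets a record. So let $\sigma_{i+1}$ be the least integer larger than $\sigma_i$ with $v(\sigma_{i+1})>v(\sigma_i)$, and write $v_i=v(\sigma_i)$ and $u_i=v_i+\sigma_i$. Both sequences increase to infinity. We have $v_i\ge v(\sigma_{i+1}-1)\ge\tau_2(\sigma_{i+1}-1)$, and hence
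\begin{equation}\label{eq:rec}
\sigma_i\le\frac{v_i}{\tau_2},\qquad \sigma_{i+1}\le\frac{v_i}{\tau_2}+1,\qquad v_{i+1}\le Gv_i+\tau_1.
\end{equation}
Define
\[
\varphi_j=\frac{G^{R-j}-1}{G^{R-1}-1}.
\]
Then $0<\varphi_j\le1$ for $1\le j<R$, and $G^{R-1}-1=\tau_2(G-1)$ gives
\begin{equation}\label{eq:phi}
\varphi_{j-1}-\frac1{\tau_2}=G\varphi_j,\qquad\qquad E_j\varphi_j=G+\frac1{\tau_2}.
\end{equation}
We say that $Z$ has index $i\ge1$ if $u_i+c<s(Z)\le u_{i+1}+c$, and index $0$ if $s(Z)\le u_1+c$. In the latter case $w(Z)\le O(1)$ by (i). We claim that for $1\le j<R$, every $Z\in\cZ_j$ of index $i\ge1$ satisfies
\begin{equation}\label{eq:claim}
w(Z)\le s(Z)-\varphi_jv_i+O(1).
\end{equation}
This implies the lemma, since $s(Z)\le u_{i+1}+c\le E_j\varphi_jv_i+O(1)$ by \eqref{eq:rec}, \eqref{eq:phi}.

We prove \eqref{eq:claim} by induction on $j$. Apply (ii) with $\sigma=\sigma_i$. If \eqref{eq:stop} holds, then $w(Z)\le s(Z)-v_i+c$ and we are done. This covers $j=1$. Otherwise we obtain $Z'\in\cZ_{j-1}$ as in \eqref{eq:step}. Its index $l$ is at most $i$.

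\underline{Case 1}: $l<i$. If $l\ge1$, then the induction hypothesis and \eqref{eq:rec}, \eqref{eq:phi} yield
\begin{align*}
w(Z')&\le v_{l+1}+\sigma_{l+1}-\varphi_{j-1}v_l+O(1)\le v_{l+1}-G\varphi_jv_l+O(1)\\
&\le(1-\varphi_j)v_{l+1}+O(1)\le(1-\varphi_j)v_i+O(1).
\end{align*}
The final bound is also true if $l=0$. Since $\sigma_i-y\le-v_i$, we get \eqref{eq:claim} from \eqref{eq:step}.

\underline{Case 2}: $l=i$. By the induction hypothesis and $s(Z')\le y+c$ we have $w(Z')\le y-\varphi_{j-1}v_i+O(1)$. Hence
\[
w(Z)\le s(Z)+\sigma_i-\varphi_{j-1}v_i+O(1)\le s(Z)-G\varphi_jv_i+O(1),
\]
which is stronger than \eqref{eq:claim}.
\end{proof}

\subsection{Removing the error terms}\label{remove}

The numbers $R$ and $E_d$ depend continuously on $\tau_1,\tau_2$. When proving the lower bounds for $\rk\theta$ and $\trdeg\theta$ and the estimates \eqref{eq:m1}, \eqref{eq:m2}, we may therefore increase $\tau_1$ and decrease $\tau_2$ slightly. Applying (N) resp. (P) with $Q^{1-\delta}$ resp. $N^{1-\delta}$ for small $\delta>0$, we may then assume that all terms $o(1)$ in the hypotheses vanish.

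\section{Proof of Theorem~\ref{t1}}\label{lin}

\subsection{Existence}

Keep the notation of Section~\ref{pattern}. Points realizing the regular graph were constructed by Roy \cite{roy}. We need less, and a recursion of Jacobi--Perron type suffices. For $i\ge1$ let
\[
A_i=\lceil\exp(p_{i+n}-p_i)\rceil=\lceil\exp(b_i-b_{i-1})\rceil.
\]
There are positive reals $y_0=1,y_1,y_2,\ldots$ with
\begin{equation}\label{eq:y}
y_{i-1}=A_iy_i+y_{i+n},\qquad A_iy_i\le y_{i-1}\le(A_i+1)y_i\qquad\quad(i\ge1).
\end{equation}
Indeed, for given $K$ put $y_K=1$ and $y_i=0$ for $i>K$, and solve the recursion backwards. The resulting sequence is non-increasing, so \eqref{eq:y} holds for $i\le K$. Now normalize to $y_0=1$ and let $K\to\infty$ along a subsequence on which every $y_i$ converges.

Let $\theta=(y_0,\ldots,y_n)$. Let $x_0,\ldots,x_n$ be the standard basis of $\Z^{n+1}$ and put
\[
x_{i+n}=x_{i-1}-A_ix_i\qquad(i\ge1).
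\]
Any $n+1$ consecutive vectors form a basis of $\Z^{n+1}$, and $x_i\cdot\theta=y_i$. By induction
\begin{equation}\label{eq:xi}
\log\|x_i\|\le p_i+O(i),\qquad -\log|x_i\cdot\theta|=b_i+O(i)\qquad\quad(i\ge1).
\end{equation}
By \eqref{eq:cover} with $\sigma=\log Q$, the point $\theta$ satisfies (N). Clearly $\rk\theta\le n+1=\lceil R\rceil$. Appending suitable coordinates preserves (N) and gives every rank $r\ge R$.

Now assume $R=n+1$ and let $1\le d\le n$. Let $\cL_i$ be the orthogonal complement of $x_i,\ldots,x_{i+n-d}$, which has dimension $d$. Let $X$ be the exterior product of these vectors and put $h_i=p_i+\cdots+p_{i+n-d}$, so that $q_i=E_dh_i$. Then
\[
H(\cL_i)\le\|X\|\le\exp(h_i+O(i)).
\]
The contraction of $X$ with $\theta$ has norm $\|X\|\dist(\theta,\cL_i)$. Expanding it and using \eqref{eq:xi}, we find
\[
H(\cL_i)\dist(\theta,\cL_i)\le\sum_{l=i}^{i+n-d}\exp(h_i-q_l+O(i))\le\exp(-(E_d-1)h_i+O(i)).
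\]
Hence $H(\cL_i)^{E}\dist(\theta,\cL_i)\to0$ for every $E<E_d$. So $E_d$ cannot be lowered.

\subsection{Non-existence and the measure}

Let $\theta$ satisfy (N). We rescale so that $\|\theta\|=1/2$. By Section~\ref{remove} we may assume that for all integers $\sigma\ge\sigma_1$ there is $x_\sigma\in\Z^m$ with
\begin{equation}\label{eq:exact}
\|x_\sigma\|\le e^\sigma,\qquad e^{-\tau_1\sigma}\le|x_\sigma\cdot\theta|\le e^{-\tau_2\sigma}.
\end{equation}

\begin{proposition}\label{p1}
Assume \eqref{eq:exact} and $1/2\le\|\theta\|\le1$. Let $\cL$ be a rational subspace of dimension $d$, where $1\le d<R$ and $\theta\notin\cL$. Then $\dist(\theta,\cL)\gg H(\cL)^{-E_d}$, with a constant depending only on $\sigma_1,\tau_1,\tau_2$.
\end{proposition}

\begin{proof}
Let $\cZ_j$ be the set of $j$-dimensional rational subspaces not containing $\theta$. Put
\[
u(\sigma)=\sigma-\log|x_\sigma\cdot\theta|,\qquad s(\cL)=-\log\dist(\theta,\cL),\qquad w(\cL)=s(\cL)-\log H(\cL).
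\]
The conclusion of Lemma~\ref{descent} is then the assertion, and its hypothesis (i) is clear. We check (ii) with $y=u(\sigma)$, by the geometric step of Nesterenko's proof.

Write $x=x_\sigma$ and $\delta=\dist(\theta,\cL)$, and assume $\delta<e^{-y}$. Any subspace orthogonal to $x$ has distance at least $|x\cdot\theta|/\|x\|\ge e^{-y}$ from $\theta$. Therefore $\cL'=\cL\cap x^\perp$ has codimension one in $\cL$, and $s(\cL')\le y<s(\cL)$. Let $\bar x,\bar\theta$ be the orthogonal projections of $x,\theta$ to $\cL$. An integer point of $\cL\setminus\cL'$ has distance at least $1/\|\bar x\|$ from $\cL'$, so $H(\cL')\le\|\bar x\|H(\cL)$. Moreover
\[
\dist(\theta,\cL')\le\delta+\frac{|x\cdot\bar\theta|}{\|\bar x\|}\le\frac{|x\cdot\theta|+2\|x\|\delta}{\|\bar x\|}\le\frac{3e^{\sigma-y}}{\|\bar x\|}.
\]
Multiplying the two estimates we get
\[
w(\cL)\le w(\cL')+\sigma+s(\cL)-y+\log3.
\]
If $\dim\cL\ge2$ this is \eqref{eq:step}. If $\dim\cL=1$, then $w(\cL')=-\log\|\theta\|\le\log2$ and we obtain \eqref{eq:stop}. So the lemma applies with $c=\log6$.
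\end{proof}

Suppose that $\rk\theta<R$. Then $\theta$ lies in a rational subspace $\cL$ of dimension $\rk\theta$. For $0<\zeta\le1/2$ the point $(\theta,\zeta)\in\R^{m+1}$ satisfies \eqref{eq:exact} with the vectors $(x_\sigma,0)$, and it has distance $\zeta$ from $\cL\times\{0\}$. For small $\zeta$ this contradicts Proposition~\ref{p1}. Thus $\rk\theta\ge R$. The proposition now applies to all rational subspaces of dimension $1\le d<R$ and gives \eqref{eq:m1}. Theorem~\ref{t1} is proved.

\section{Proof of Theorem~\ref{t2}}\label{alg}

\subsection{Existence}

We follow the pattern of Section~\ref{pattern} on a doubly logarithmic scale, with powers in place of multiples. For $i\ge1$ let
\[
M_i=\lceil\exp(p_{i+n}-p_{i-1})\rceil=\lceil\exp(q_i-q_{i-1})\rceil\ge2.
\]
There are positive reals $y_0=1/4,y_1,y_2,\ldots$ with
\begin{equation}\label{eq:yy}
y_i=y_{i-1}^{M_i}+y_{i+n},\qquad y_{i-1}^{M_i}\le y_i\le2y_{i-1}^{M_i}\qquad\quad(i\ge1).
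\end{equation}
To see this, given $(\epsilon_i)_{i\ge1}\in[0,1]^{\mathbb N}$ define $y_i=(1+\epsilon_i)y_{i-1}^{M_i}$. Then $y_i\le2y_{i-1}^2\le y_{i-1}/2$ for all $i$, so $y_{i+n}\le y_i/2\le y_{i-1}^{M_i}$. Thus $(\epsilon_i)\mapsto(y_{i+n}/y_{i-1}^{M_i})$ is a self-map of $[0,1]^{\mathbb N}$, continuous for the product topology. By Schauder's theorem it has a fixed point, and this gives \eqref{eq:yy}. Since $-\log y_{i-1}\ge\log4$, the quotient $\log y_i/\log y_{i-1}$ lies between $3M_i/4$ and $M_i$. Hence
\begin{equation}\label{eq:loglog}
\log(-\log y_i)=q_i+O(i)\qquad(i\ge1).
\end{equation}

Define $F_i\in\Z[X_0,\ldots,X_n]$ by $F_i=X_i$ for $0\le i\le n$ and
\[
F_{i+n}=F_i-F_{i-1}^{M_i}\qquad(i\ge1).
\]
Then $F_i(y_0,\ldots,y_n)=y_i\neq0$. Let $\ell(F)$ be the degree of $F$ plus the logarithm of the sum of the moduli of its coefficients, so that $t(F^e)\le e\,\ell(F)$ for integers $e\ge1$. From $\ell(F_{i+n})\le\ell(F_i)+M_i\ell(F_{i-1})+1$ we get $\log\ell(F_i)\le p_i+O(i)$ by induction. Finally put
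\[
\theta=(y_1,\ldots,y_n),\qquad P_i=4^{\deg F_i}F_i(1/4,X_1,\ldots,X_n)\in\Z[X_1,\ldots,X_n].
\]
As $q_i-p_i$ grows exponentially, the factor $4^{\deg F_i}$ does not affect \eqref{eq:loglog}. So for large $i$ we have
\begin{equation}\label{eq:Pi}
\log\ell(P_i)\le p_i+O(i),\qquad \log(-\log P_i(\theta))=q_i+O(i).
\end{equation}
Given large $N$, choose $i$ as in \eqref{eq:cover} for $\sigma=\log N$, and let $P$ be the power of $P_i$ with exponent $\lceil\exp(\sigma-p_i)\rceil$. Then
\[
\log t(P)\le\sigma+o(\sigma),\qquad \log(-\log P(\theta))=\sigma+b_i+o(\sigma).
\]
By \eqref{eq:cover}, this single polynomial shows that $\theta$ satisfies (P$_0$). Clearly $1+\trdeg\theta\le\lceil R\rceil$, and appending coordinates gives every $k$ with $1+k\ge R$. If $R=n+1$ then $q_i=E_np_i$, so \eqref{eq:Pi} shows that $E_n$ cannot be lowered in \eqref{eq:m2}.

\subsection{Tools from elimination theory}

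We use the formalism of \cite[Chapter~3, \S4]{lnm}. All ideals are non-zero homogeneous ideals of $\Q[X_0,\ldots,X_m]$ of projective dimension $\dim I\ge0$. To an unmixed ideal $I$ and $\omega\in\C^{m+1}\setminus\{0\}$ one associates, via the Chow form, a degree $\deg I\ge1$, a height $h(I)\ge0$ and an absolute value $|I(\omega)|$. Put $t(I)=\deg I+h(I)$. Let $\rho(I)\le2$ be the least projective distance
\[
\frac{\max_{i,j}|\omega_i\beta_j-\omega_j\beta_i|}{\max_i|\omega_i|\,\max_i|\beta_i|}
\]
from $\omega$ to a zero $\beta$ of $I$. We always take $\omega=(1,\theta)$, and identify a non-constant $P\in\Z[X_1,\ldots,X_m]$ with its homogenization. The normalized value $\|P\|_\omega$ of \cite{lnm} is then at most $|P(\theta)|$. The following statements hold with a constant $c_0\ge1$ depending only on $m$. The numbers in brackets refer to \cite[Chapter~3]{lnm}.

\begin{itemize}
\item[(E1)] (Proposition 4.7) If $\fp_l$ are the associated primes of an unmixed ideal $I$, there are integers $k_l\ge1$ with
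\[
\sum_lk_lt(\fp_l)\le c_0t(I),\qquad\sum_lk_l\log|\fp_l(\omega)|\le\log|I(\omega)|+c_0t(I).
\]
\item[(E2)] (Proposition 4.8) The principal ideal $I=(P)$ satisfies $t(I)\le c_0t(P)$ and $\log|I(\omega)|\le\log|P(\theta)|+c_0t(P)$.
\item[(E3)] (Proposition 4.13, Corollary 4.10) Every prime $\fp$ satisfies
\[
c_0t(\fp)(\log\rho(\fp)-1)\le\log|\fp(\omega)|\le\log\rho(\fp)+c_0t(\fp).
\]
\item[(E4)] (Proposition 4.11) Let $\fp$ be prime and $P\notin\fp$. Put $\Delta=|\fp(\omega)|$ if $\|P\|_\omega\le\rho(\fp)$, and $\Delta=\|P\|_\omega$ otherwise. If $\dim\fp\ge1$, there is an unmixed ideal $J$ of dimension $\dim\fp-1$, with the same zeros as $(\fp,P)$, such that
\[
t(J)\le c_0t(\fp)t(P),\qquad\log|J(\omega)|\le\log\Delta+c_0t(\fp)t(P).
\]
If $\dim\fp=0$, then $0\le\log\Delta+c_0t(\fp)t(P)$.
\end{itemize}

\subsection{Descent for prime ideals}

Let $\theta$ satisfy (P). By Section~\ref{remove} we may assume that for all integers $\sigma\ge\sigma_1$ we have a finite set $\cF_\sigma$ of non-zero integer polynomials with
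\begin{equation}\label{eq:exact2}
\max_{P\in\cF_\sigma}t(P)\le e^\sigma,\qquad 0<\max_{P\in\cF_\sigma}|P(\theta)|\le\exp(-e^{(1+\tau_2)\sigma}),
\end{equation}
and with finitely many common zeros in the open ball $B_\sigma$ of radius $\exp(-e^{(1+\tau_1)\sigma})$ around $\theta$. These polynomials are non-constant. We identify $z\in\C^m$ with $(1:z)$.

\begin{proposition}\label{p2}
Assume \eqref{eq:exact2}. Let $\fp_0$ be a prime of dimension $d-1$, where $1\le d<R$, such that $\theta$ is not a zero of $\fp_0$. Assume that for all $\sigma\ge\sigma_1$, no zero of $\fp_0$ in $B_\sigma$ is a common zero of $\cF_\sigma$. Then
\[
-\log|\fp_0(\omega)|\le C\,t(\fp_0)^{E_d},
\]
where $C$ depends only on $m,\sigma_1,\tau_1,\tau_2$ and an upper bound for $\|\theta\|$.
\end{proposition}

\begin{proof}
All constants below depend only on the listed data. Let $\cZ_j$ be the set of primes of dimension $j-1$ that contain $\fp_0$. None of them vanishes at $\theta$. Put
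\[
W(\fp)=\frac{-\log|\fp(\omega)|}{t(\fp)},\qquad w(\fp)=\log\max\{1,W(\fp)\},\qquad s(\fp)=\log\max\{1,-\log\rho(\fp)\}.
\]
By (E3) we have
\begin{equation}\label{eq:sw}
w(\fp)\le s(\fp)+O(1),\qquad s(\fp)\le w(\fp)+\log t(\fp)+O(1).
\end{equation}
The first estimate is hypothesis (i) of Lemma~\ref{descent}. For $P\in\cF_\sigma$ let $u(P)=\log(-\log|P(\theta)|)$, which may be $+\infty$, and define
\[
u(\sigma)=\min\Big\{(1+\tau_1)\sigma,\ \min_{P\in\cF_\sigma}u(P)\Big\}\ge(1+\tau_2)\sigma.
\]

\underline{Step 1}: We bound $s(\fp)$ when $\fp$ contains some of the polynomials. Unless $s(\fp)=O(1)$, the ideal $\fp$ has an affine zero $z$ with $\|z-\theta\|\ll\rho(\fp)$. If $P\in\cF_\sigma\cap\fp$, the mean value theorem gives $|P(\theta)|\le\rho(\fp)\exp(O(e^\sigma))$. As $u(P)\ge\sigma$, in either case we get
\begin{equation}\label{eq:in}
s(\fp)\le u(P)+O(1)\qquad(P\in\cF_\sigma\cap\fp).
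\end{equation}
If $\cF_\sigma\subseteq\fp$, then moreover $z\notin B_\sigma$ by assumption, and so $s(\fp)\le u(\sigma)+O(1)$.

\underline{Step 2}: We verify (ii). Let $c$ be large and assume $s:=s(\fp)>u(\sigma)+c$. By Step~1 there is $P\in\cF_\sigma\setminus\fp$. Put
\[
y=\min\{u(P),s\}\in[u(\sigma),s],\qquad\eta=\lceil e^{s-y}\rceil,\qquad T=e^{\sigma+s-y}.
\]
Then $t(P^\eta)\ll T$ and $|P(\theta)|^\eta\le\exp(-e^s)\le\rho(\fp)$. Hence (E4) applies to $P^\eta$ with $\Delta=|\fp(\omega)|$. Let $c_1$ be a large constant. If $W(\fp)\le2c_1T$, then \eqref{eq:stop} holds. Otherwise (E4) forces $\dim\fp\ge1$, and by (E1) the associated primes $\fq_l$ of the resulting ideal $J$ satisfy
\[
\sum_lk_lt(\fq_l)\le c_1Tt(\fp),\qquad\sum_lk_lt(\fq_l)W(\fq_l)\ge t(\fp)(W(\fp)-c_1T)\ge\frac{t(\fp)W(\fp)}2.
\]
So one of them, say $\fq$, has $W(\fq)\ge W(\fp)/(2c_1T)$. This is the second inequality of \eqref{eq:step}. Since $\fq\supseteq\fp$ we have $s(\fq)\le s$, and since $P\in\fq$ we have $s(\fq)\le u(P)+O(1)$ by \eqref{eq:in}. This gives the first inequality of \eqref{eq:step}.

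Lemma~\ref{descent} and the second estimate in \eqref{eq:sw} now yield
\[
w(\fp_0)\le\left(1-\frac1{E_d}\right)\big(w(\fp_0)+\log t(\fp_0)\big)+O(1).
\]
Thus $w(\fp_0)\le(E_d-1)\log t(\fp_0)+O(1)$, which is the assertion.
\end{proof}

\subsection{Non-existence and the measure}

Suppose that $k=\trdeg\theta$ satisfies $1+k<R$. Then $\tau_2>k$ by \eqref{eq:equiv}. We add a coordinate. Let $\fp_0\subseteq\Q[X_0,\ldots,X_{m+1}]$ be the prime ideal generated by the forms vanishing at $\omega=(1,\theta,0)$. It has dimension $k$ and contains $X_{m+1}$.

We first dispose of the isolated zeros permitted in (P), by an argument that goes back to \cite{phil}. Let $Y_\sigma$ be the finite set of common zeros $z\in B_\sigma$ of $\cF_\sigma$ for which $(z,0)$ is a zero of $\fp_0$. We claim that $Y_\sigma$ is empty for large $\sigma$.

Let $z\in Y_\sigma$. A prime $\fp\supseteq\fp_0$ of positive dimension that vanishes at $(z,0)$ has infinitely many zeros in $B_\sigma\times\{0\}$, so it does not contain $\cF_\sigma$. Applying (E4) and (E1) $k$ times, we thus find a prime $\fq$ of dimension $0$ that vanishes at $(z,0)$ and has $t(\fq)\ll e^{k\sigma}$. Suppose that $P(z)\ne0$ for some $P\in\cF_{\sigma-1}$. Then (E4) and (E3) give
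\[
0\le\max\{\log|P(\theta)|,\log|\fq(\omega)|\}+O(e^{(k+1)\sigma})\le-e^{(1+\tau_2)(\sigma-1)}+O(e^{(k+1)\sigma}),
\]
which is false for large $\sigma$ because $\tau_2>k$. Hence $Y_\sigma\subseteq Y_{\sigma-1}$ for all large $\sigma$. A point that lies in all these sets equals $\theta$, which is excluded by \eqref{eq:exact2}. As the sets are finite, the claim follows.

We enlarge $\sigma_1$ so that $Y_\sigma$ is empty for all $\sigma\ge\sigma_1$. For $0<\zeta\le1$, Proposition~\ref{p2} then applies to the point $(\theta,\zeta)$, the same sets $\cF_\sigma$ and the ideal $\fp_0$. It bounds $|\fp_0(1,\theta,\zeta)|$ from below independently of $\zeta$. But this quantity tends to $0$ with $\zeta$ by (E3). This contradiction shows $1+\trdeg\theta\ge R$.

Finally assume (P$_0$) and $m<R$, and return to $\omega=(1,\theta)$. By what we just proved, the coordinates of $\theta$ are algebraically independent. So Proposition~\ref{p2} applies with $d=m$ to each associated prime $\fp_l$ of a principal ideal $(P)$. By (E1) and (E2) we conclude
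\[
-\log|P(\theta)|\le C\sum_lk_lt(\fp_l)^{E_m}+O(t(P))\ll t(P)^{E_m}.
\]
In view of Section~\ref{remove} this gives \eqref{eq:m2}. Theorem~\ref{t2} is proved.

\section{Final comments relating to work of Marnat and Moshchevitin}\label{final}

Let $1,\xi_1,\ldots,\xi_n$ be real and linearly independent over $\Q$. Let $\alpha$ and $\widehat\alpha$ be the ordinary and the uniform exponent of the associated linear form, and assume $\widehat\alpha<\alpha<\infty$. Then (N) holds with $\tau_1=\alpha$ and $\tau_2=\widehat\alpha$. By \eqref{eq:equiv}, Theorem~\ref{t1} becomes
\[
\widehat\alpha\le1+G+\cdots+G^{n-1},\qquad G=\alpha/\widehat\alpha.
\]
This is the inequality of Marnat and Moshchevitin \cite{mamo} for linear forms, which was conjectured in \cite{ss} and also proved by Rivard-Cooke \cite{rc}. German and Moshchevitin \cite{gm} had already related Nesterenko's criterion to inequalities between exponents. The lower bound in Theorem~\ref{t1} is not a formal consequence of \cite{mamo}. Indeed, (N) says nothing about forms other than the given ones, and it holds for many points whose ordinary exponent is infinite.

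Theorem~\ref{t2} yields a non-linear analogue. Let $\theta\in\C^m$ have algebraically independent coordinates. Let $\tau$ resp. $\widehat\tau$ be the supremum of the $a$ for which
\[
t(P)\le N,\qquad0<|P(\theta)|\le\exp(-N^a)
\]
has a solution $P\in\Z[X_1,\ldots,X_m]$ for arbitrarily large resp. for all large $N$. So $\tau$ is the transcendence type of $\theta$, and $\tau\ge\widehat\tau\ge m+1$ by the box principle.

\begin{corollary}
If $\widehat\tau<\tau<\infty$, then
\[
\widehat\tau-1\le1+G+\cdots+G^{m-1},\qquad G=\frac{\tau-1}{\widehat\tau-1}.
\]
For every $m\ge1$ and $G>1$ there is $\theta\in\R^m$ with this ratio for which equality holds.
\end{corollary}

\begin{proof}
Hypothesis (P$_0$) holds with $\tau_1=\tau-1$ and $\tau_2=\widehat\tau-1$, which gives the inequality. Conversely let $\tau_2=1+G+\cdots+G^{m-1}$ and $\tau_1=G\tau_2$. Then $R=m+1$ and $E_m=1+\tau_1$. So the extremal point of Theorem~\ref{t2} has $\tau=1+\tau_1$ and $\widehat\tau\ge1+\tau_2$. If the last estimate were strict, then (P$_0$) would hold with the same $\tau_1$ and a slightly larger $\tau_2$, contrary to Theorem~\ref{t2} and \eqref{eq:equiv}.
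\end{proof}

Lastly, our theorems also cover sparse sequences. Suppose the forms in (N) are available only for $Q$ in an increasing unbounded sequence with $\limsup\log Q_{i+1}/\log Q_i\le\gamma$. Using the form attached to $Q_i$ for all $Q\in[Q_i,Q_{i+1})$, we see that (N) holds with $\tau_2/\gamma$ in place of $\tau_2$. Hence
\[
\rk\theta\ge1+\frac{\log(1+\tau_1-\tau_2/\gamma)}{\log(\gamma\tau_1/\tau_2)}.
\]
For $\gamma>1$ this applies to $\tau_1=\tau_2$ as well. Taking powers of the polynomials, one gets the same bound for $1+\trdeg\theta$ under the corresponding sparse form of (P).

\end{document}
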